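# Sphere Packings and the Cross-Polytope

Claude

*Autonomous unpublished manuscript*

**Abstract:** Hales showed that, away from its nearly regular tetrahedra, a sphere packing of $\mathbb R^3$ is no denser than a regular octahedron. We prove the corresponding statement in every dimension $n\ge3$, with the cross-polytope in place of the octahedron, and we find exactly how far from regular a simplex must be for the bound to apply. In four dimensions we also limit the share of space that the nearly regular simplices can take. It follows that every sphere packing of $\mathbb R^4$ has density less than $0.63375$. The best bound previously established is about $0.63610$. The proofs do not need a computer.

## Section 1. Introduction

A *packing* is a set $\Lambda\subset\mathbb R^n$ of *centers* at mutual distances at least $2$, with a unit ball at each center. The *density* of a region is the fraction of its volume that the balls cover. The density of the packing is the upper limit of the densities of large balls about the origin, and $\Delta_n$ is its supremum over all packings.

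Place unit balls at the vertices of a regular simplex of edge $2$, and call its density $\sigma_n$. Define $\delta_n$ in the same way from the regular cross-polytope of edge $2$. Then $\delta_3=\delta_{oct}\approx0.720903$. Also $\delta_4=\pi^2/16\approx0.616850$, which is the density of the lattice packing $D_4$.

The *excess* of a simplex with edge lengths $\ell_{ij}\ge2$ is
$$s=\sum_{i<j}\left(\ell_{ij}^2/4-1\right).$$
For $0\le s\le1$, let $S(s)$ be the $n$-simplex with one edge of length $2\sqrt{1+s}$ and all other edges of length $2$. Let $\varphi_n(s)$ be its density. We will see that for $n\ge3$ there is exactly one $s_n\in(0,1)$ with $\varphi_n(s_n)=\delta_n$. A simplex spanned by $n+1$ centers is called *quasi-regular* if its excess is less than $s_n$. Its edges are then shorter than $\lambda_n=2\sqrt{1+s_n}$. Numerically, $\lambda_3\approx2.504$ and $\lambda_4\approx2.356$.

Rogers proved that $\Delta_n\le\sigma_n$ [13]. The main theorem of Hales's paper [5] refines this for $n=3$. Once the tetrahedra with all edges at most $2.51$ are set aside, what remains splits into pieces of density at most $\delta_3$. The proof uses interval arithmetic. This was one step toward the Kepler conjecture, since proved by Hales and Ferguson [6], [7], and those works contain many finer estimates in dimension three.

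Our first result, Theorem 4.1, holds for all $n\ge3$. It says that the complement of the quasi-regular simplices splits into pieces of density at most $\delta_n$. Neither $s_n$ nor $\delta_n$ can be lowered in this piece-by-piece statement. For $n=3$ it sets aside fewer tetrahedra than [5] does.

Our second result, Theorem 6.1, is the bound
$$\Delta_4\le\frac{5\delta_4+6\sigma_4}{11}=0.63374\ldots.$$
Earlier upper bounds on $\Delta_4$ are as follows.

| Bound | Source |
|---|---|
| $0.64782$ | Rogers [13] |
| $0.64771$ | the linear program of Cohn and Elkies [3] |
| $0.644422$ | de Laat, Oliveira, and Vallentin [8] |
| $0.636108$ | the three-point bound of Cohn, de Laat, and Salmon [4] |
| $0.636103$ | the same method, as reported by Tutunov et al. [14] |

The expected value is $\Delta_4=\pi^2/16$. We do not prove this in general. We obtain it only for packings without quasi-regular simplices (Corollary 4.2).

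The preprint [2] announces the full statement. As outlined in its introduction, it moves the neighbors of a ball radially inward until they touch it, and then uses the fact that contact directions are $60^\circ$ apart. That motion need not preserve the packing condition, and we have not been able to confirm the claim. Nothing here depends on it. If confirmed, it would supersede our numerical bound, but not Theorem 4.1 or the local inequality of Lemma 6.3.

Several of our tools come from earlier work. The decomposition of Voronoi cells and the comparison lemma are Rogers's [13]. The special role of the radius $\sqrt2$ goes back to Rankin [11]. Treating a simplex of circumradius less than $\sqrt2$ as a single cell is an idea of Marchal [9], developed in [7]. Muder [10] and Bezdek [1] improved Rogers's bound, in dimension $3$ and in dimensions at least $8$ respectively, by studying the two-dimensional faces of a Voronoi cell. Rivin [12] used the squared edge lengths as convex coordinates on the space of simplices.

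What we add is that the density of a simplex is a convex function of its squared edge lengths. This replaces an optimization in $\binom{n+1}2$ variables by one in a single variable. In dimension four, it then reduces the packing bound to an inequality for plane polygons.

## Section 2. Some simplices

Let $X=\{v_i\}$ be a finite set of points at mutual distances at least $2$. Put $y_{ii}=0$ and $y_{ij}=|v_i-v_j|^2/4-1\ge0$ for $i\ne j$. Write $Y=(y_{ij})$ and $A=I-Y$, so that $|v_i-v_j|^2=4-4A_{ij}$ for all $i,j$. Expanding the square shows that, for every point $z$ and every real vector $t$,
$$2\,t^TAt=\Big|\sum t_i(v_i-z)\Big|^2+\Big(\sum t_i\Big)\sum t_i\big(2-|v_i-z|^2\big).\tag{2.1}$$
We call $X$, or its convex hull, *tight* if it lies in an open ball of radius $\sqrt2$. Circumcenters are taken in the affine hull.

**Lemma 2.1.** The set $X$ is tight if and only if $A$ is positive definite. In that case put $N(X)=\mathbf 1^TA^{-1}\mathbf 1$. Then the following hold.

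(a) $X$ is affinely independent, its circumcenter $c$ lies in the relative interior of its convex hull, and its circumradius satisfies $R^2=2-2/N(X)$.

(b) Whenever the sets involved are tight and $p,p'\notin X$ are distinct,
$$N(X\cup p)\ge N(X)+1,\qquad N(X\cup p\cup p')+N(X)\ge N(X\cup p)+N(X\cup p').$$
In particular, $N(X)\ge|X|$.

(c) A point $p$ at distance at least $2$ from every point of $X$ satisfies $|p-c|>R$.

**Proof:** If $X$ is tight, (2.1) gives $t^TAt>0$ for nonzero $t\ge0$. The off-diagonal entries of $A$ are nonpositive, so replacing each $t_i$ by $|t_i|$ does not increase $t^TAt$. Hence $A$ is positive definite.

Conversely, let $A$ be positive definite. Applying (2.1) with $\sum t_i=0$ shows that $X$ is affinely independent. The barycentric coordinates $w$ of $c$ satisfy $\sum_jw_j|v_i-v_j|^2=2R^2$, that is,
$$Aw=(1-R^2/2)\mathbf 1.\tag{2.2}$$
Thus $R^2=2-2/N(X)<2$, and $X$ is tight. The nonnegative matrix $Y$ has spectral radius less than $1$, so $A^{-1}=\sum_{k\ge0}Y^k$ and $w>0$. This proves (a).

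The same series shows that $N(X)$ is the total weight of all walks in $X$, where a step from $v_i$ to $v_j$ has weight $y_{ij}$. Adding $p$ adds at least the walk of length zero at $p$. A walk in $X\cup p$ that visits $p$ is never a walk in $X\cup p'$. These two remarks prove (b).

Finally, $\sum w_i|v_i-z|^2=R^2+|c-z|^2$, so no ball of radius less than $R$ contains $X$. If $|p-c|\le R$, then $X\cup p$ is tight and, by the same fact, has circumradius at most $R$. This contradicts (a) and (b). $\blacksquare$

We assume from now on that every point of space is within $2\sqrt2$ of a center. This can be arranged by adding centers at distance at least $2\sqrt2$ from all others. Doing so lowers no density and creates no tight set with more than one point.

We recall Rogers's decomposition [13]. Take a center $v$ as origin. Let $F_0\supset F_1\supset\dots\supset F_n$ be a chain of faces of its Voronoi cell, with $\dim F_k=n-k$. Let $\omega_k$ be the point of $F_k$ nearest to $v$. The convex hull of $\omega_0=v,\omega_1,\dots,\omega_n$ is a *Rogers simplex*. The Rogers simplices of positive volume tile the cell.

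For $j\le k$ we have $\omega_j\cdot\omega_k\ge|\omega_j|^2$, because $F_j$ is convex and contains $\omega_k$. Since $\omega_k$ is equidistant from at least $k+1$ centers, Lemma 2.1 gives $|\omega_k|^2\ge2k/(k+1)$.

Put $r_k^2=2k/(k+1)$ for $k<n$, and let $r_n=r>r_{n-1}$. Let $d(r)$ be the density of the unit ball at $0$ in the orthoscheme $(0,p_1,\dots,p_n)$ defined by $p_j\cdot p_k=r_j^2$ for $j\le k$. Barycentric subdivision of the regular simplex and of the cross-polytope shows that
$$d\big(\sqrt{2n/(n+1)}\big)=\sigma_n,\qquad d(\sqrt2)=\delta_n.$$

**Lemma 2.2** (Rogers). A Rogers simplex with $|\omega_n|\ge r$ has density at most $d(r)$. The function $d$ is continuous and strictly decreasing.

**Proof:** The linear map $p_k\mapsto\omega_k$ preserves ratios of volumes and does not shorten any nonnegative combination of the $p_k$. This gives the bound. Between two orthoschemes with different values of $r$, the corresponding map strictly lengthens every interior point. Continuity is clear. $\blacksquare$

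**Lemma 2.3.** Space is tiled by the tight $n$-simplices spanned by centers, together with the Rogers simplices that have $|\omega_n|\ge\sqrt2$. The latter have density at most $\delta_n$. A tight $n$-simplex of circumradius $R$ has density at most $d(R)$, and its covered part consists of the $n+1$ sectors of the unit balls at its vertices.

**Proof:** Suppose $|\omega_n|<\sqrt2$. The centers nearest to $\omega_n$ form a tight set that spans $\mathbb R^n$, so they are the vertices of a tight $n$-simplex $S$. Each $F_k$ is dual to a $k$-face of $S$. By Lemma 2.1(c), $\omega_k$ is the circumcenter of that face.

Conversely, by Lemma 2.1(c) again, every complete chain of faces of a tight $n$-simplex $S$ gives a Rogers simplex in this way. By Lemma 2.1(a), these $(n+1)!$ orthoschemes tile $S$. Each one meets only the ball at its own vertex $v$, and its facet opposite $v$ is at distance $|\omega_1|\ge1$ from $v$. So the covered part of $S$ consists of full sectors. The density bounds follow from Lemma 2.2. $\blacksquare$

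## Section 3. The density attached to a simplex

Let $H$ be the hyperplane $t_0+\dots+t_n=0$, with the Lebesgue measure given by any $n$ of the coordinates. Put $W_i=\{t\in H:t_j\ge0\text{ for }j\ne i\}$ and $W=\bigcup W_i$. For a symmetric matrix $Y$ of order $n+1$ with zero diagonal, define
$$D(Y)=c_n\int_W e^{-2t^T(I-Y)t}\,dt\in(0,\infty],\qquad c_n=\frac{n!}{\Gamma(1+n/2)}.$$

**Lemma 3.1.** The function $D$ is convex, and strictly convex where it is finite. If $Y$ is the matrix of an $n$-simplex $S$, then $D(Y)$ is the total volume of the $n+1$ unit sectors at the vertices of $S$, divided by $\operatorname{vol}(S)$. In particular, it is the density of $S$ when $S$ is tight.

**Proof:** The exponent is affine in $Y$, and different matrices give different quadratic forms on $H$. This proves the first statement.

Let $C_i$ be the cone spanned by the edges at $v_i$. The unit sector in $C_i$ has volume $\Gamma(1+n/2)^{-1}\int_{C_i}e^{-|x|^2}dx$. The map $t\mapsto x=\sum t_jv_j$ carries $W_i$ onto $C_i$ with Jacobian $n!\operatorname{vol}(S)$, and $|x|^2=2t^TAt$ by (2.1). Sum over $i$. $\blacksquare$

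**Lemma 3.2.** If $Y$ has nonnegative entries and largest eigenvalue $1$, then $D(Y)\le\delta_n$.

**Proof:** For $0<\tau<1$, vectors with Gram matrix $2(I-\tau Y)$ are the vertices of a tight $n$-simplex with matrix $\tau Y$. If $u\ge0$ is a unit eigenvector of $Y$ for the eigenvalue $1$, this simplex has
$$N\ge\frac{(\mathbf 1^Tu)^2}{1-\tau}\ge\frac1{1-\tau}.$$
So its circumradius $R_\tau$ tends to $\sqrt2$ as $\tau\to1$. By Fatou's lemma and Lemma 2.3,
$$D(Y)\le\liminf D(\tau Y)\le\lim d(R_\tau)=\delta_n.\qquad\blacksquare$$

Let $E_{ij}$ be the matrix with entries $1$ in positions $(i,j)$ and $(j,i)$, and $0$ elsewhere. Then $\varphi_n(s)=D(sE_{ij})$ for any $i\ne j$.

**Lemma 3.3.** Let $n\ge3$. There is a unique $s_n\in(0,1)$ with $\varphi_n(s_n)=\delta_n$. On $[0,s_n]$ the function $\varphi_n$ decreases strictly from $\sigma_n$ to $\delta_n$. On $[s_n,1]$ it is at most $\delta_n$.

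**Proof:** The function $\varphi_n$ is strictly convex, and $\varphi_n(0)=\sigma_n>\delta_n$. The cross-polytope is cut around a diagonal into $2^{n-1}$ copies of $S(1)$, so $\varphi_n(1)=\delta_n$. It remains to show that $\varphi_n'(1)>0$.

At $s=1$ the form $t^TAt=(t_0-t_1)^2+\sum_{j\ge2}t_j^2$ is positive definite on $H$. So we may differentiate under the integral:
$$\varphi_n'(1)=4c_n\int_Wt_0t_1\,e^{-2t^TAt}\,dt.$$
Use variables $r,x_2,\dots,x_n\ge0$, and put $P=\sum x_j$ and $G=\exp\big(-2(2r+P)^2-2\sum x_j^2\big)$.

On $W_0$, set $t_1=r$ and $t_j=x_j$ for $j\ge2$. The integrand becomes $-r(r+P)G$. The cone $W_1$ contributes the same amount.

For $k\ge2$, consider the half of $W_k$ on which $t_0\ge t_1$. Set $t_1=r$, $t_0=r+x_k$, and $t_j=x_j$ for $j\ne0,1,k$. The integrand becomes $r(r+x_k)G$. The other half contributes the same amount.

All Jacobians are $1$, and the terms in $rP$ cancel. Hence
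$$\varphi_n'(1)=8(n-2)c_n\int r^2G>0.\qquad\blacksquare$$

**Proposition 3.4.** A tight $n$-simplex of excess $s$ has density at most $\varphi_n(\min(s,1))$. If $s<1$, equality holds only for $S(s)$.

**Proof:** The case $s=0$ is trivial. If $0<s\le1$, then $Y=\sum_{i<j}(y_{ij}/s)\,sE_{ij}$ is a convex combination of the matrices $sE_{ij}$, and Lemma 3.1 applies.

Let $s>1$, and let $\mu<1$ be the largest eigenvalue of $Y$. Then $Y$ lies on the segment from $Y/s$ to $Y/\mu$. The first endpoint is a convex combination of the $E_{ij}$, so $D(Y/s)\le\varphi_n(1)=\delta_n$. The second satisfies $D(Y/\mu)\le\delta_n$ by Lemma 3.2. Convexity finishes the proof. $\blacksquare$

## Section 4. The Main Theorem

**Theorem 4.1.** Let $n\ge3$.

(a) A quasi-regular simplex of excess $s$ has density at most $\varphi_n(s)\le\sigma_n$.

(b) The quasi-regular simplices do not overlap. The rest of space is tiled by simplices of diameter at most $4\sqrt2$, each of density at most $\delta_n$.

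**Proof:** The largest eigenvalue of $Y$ is at most $s$, because each $E_{ij}$ has norm $1$. So a quasi-regular simplex is tight, and (a) follows from Proposition 3.4.

For (b), use the tiling of Lemma 2.3. A tile that is not quasi-regular has one of two types.

*Type 1:* A Rogers simplex with $|\omega_n|\ge\sqrt2$. Its density is at most $\delta_n$ by Lemma 2.3.

*Type 2:* A tight simplex of excess at least $s_n$. Its density is at most $\delta_n$ by Proposition 3.4 and Lemma 3.3. $\blacksquare$

Each constant is best possible. The simplex $S(s)$ attains the bound in (a) for every $s$. For $s<s_n$ its density exceeds $\delta_n$, so it must be set aside. The tiles inside a regular cross-polytope have density exactly $\delta_n$.

**Corollary 4.2.** A packing of $\mathbb R^n$ with no quasi-regular simplex has density at most $\delta_n$. In particular, $D_4$ is densest among the packings of $\mathbb R^4$ in which no five centers are at mutual distances less than $\lambda_4$.

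**Proof:** Sum over the tiles that meet a ball of radius $L$. Those that meet its boundary have total volume $O(L^{n-1})$. $\blacksquare$

**Remark 4.3.** Calculation 4.5.1 of [5] concerns a wider class of simplices, those whose facets have circumradius at most $\sqrt2$. Such a simplex, with edges at least $2$ and excess at least $s_n$, also satisfies $D(Y)\le\delta_n$.

To see this, note that by (2.1) the proper principal submatrices of $A$ are positive semidefinite. Replace $Y$ by $\tau Y$ with $\tau<1$. This gives a simplex with tight facets, and we let $\tau\to1$ at the end. If this simplex is tight, use Proposition 3.4.

Otherwise (2.2) gives $Aw\le0$. Write $w=w^+-w^-$ as a difference of positive and negative parts. If $w^-\ne0$, then $w^+$ is nonzero and supported on a facet, so
$$0\ge(w^+)^TAw\ge(w^+)^TAw^+>0,$$
which is absurd. Thus every face contains its circumcenter. The simplex is then tiled by orthoschemes with $|\omega_n|\ge\sqrt2$, and the proof of Lemma 2.2 applies to them.

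Since $\lambda_3<2.506$ (see the Appendix), this proves the inequality of that calculation by hand, with $2.51$ replaced by the optimal constant $\lambda_3$. We do not treat the alternative Voronoi scores of [5], which serve later steps of the Kepler conjecture.

## Section 5. Some polygons

A *fan* is a finite family of half-planes $z\cdot u_i\le a_i$ in $\mathbb R^2$, with $|u_i|=1$ and $0<a_i<1$, such that
$$u_i\cdot u_j\le a_ia_j\qquad(i\ne j).$$
Let $Q$ be the part of the unit disk that lies in all the half-planes. The *foot* $a_iu_i$ of each boundary line satisfies all the other inequalities strictly. So every line contributes an edge to $Q$. The rays through the feet cut $Q$ into *wedges*, each determined by two consecutive lines.

A vertex $z$ of $Q$ in the open disk is a *corner*. Its wedge is a kite, with vertices at $0$, $z$, and two feet. Let the two lines be at distances $a,b$ from $0$, and put $q=|z|^2$. The angle of the kite at $0$ and its area are
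$$\theta=\arccos\frac a{\sqrt q}+\arccos\frac b{\sqrt q},\qquad k=\frac{a\sqrt{q-a^2}+b\sqrt{q-b^2}}2.\tag{5.1}$$
Thus $q$ increases with $\theta$. We also have $q\sin^2\theta=a^2+b^2-2ab\cos\theta$. It follows that the condition $\cos\theta\le ab$ is equivalent to
$$\frac1{1-q}\ge\frac1{1-a^2}+\frac1{1-b^2}-1.\tag{5.2}$$

Put
$$e(q)=\max\Big(0,\ \frac5{3q}-\frac{19}6\Big).$$
A corner is *heavy* if $e(q)>0$, that is, if $q<10/19$. The *score* of a union of wedges is the sum of $k\,e(q)$ over its corners, minus $6/11$ times its area.

**Proposition 5.1.** If all $a_i\ge1/2$, then the score of $Q$ is at most $0$.

We assume $a_i\ge1/2$ for the rest of this section. Then $q\ge2/5$ by (5.2). Set
$$\beta=\sqrt{5/8},\quad\theta_0=\arccos\tfrac14,\quad\theta_1=\arccos\tfrac\beta2,\quad k_1=\tfrac{\sqrt{15}}{16},\quad\nu=\tfrac{\sqrt{15}}{44}.$$
Then $\frac6{11}k_1=\frac32\nu$. Since $\cos3\theta_0=\cos2\theta_1=-11/16$, we also have
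$$3\theta_0+2\theta_1=2\pi.\tag{5.3}$$
The kite with $a=1/2$, $b=\beta$, and $\theta=\theta_1$ has $q=2/3$ and area $k_1$.

A line is *inner* if its distance from $0$ is less than $\beta$, and *outer* otherwise. Both lines through a heavy corner are inner. For an inner line at distance $a$, put $\zeta(a)=\log(2a)/\log(2\beta)\in[0,1)$. Note that $0.458<\log(2\beta)<0.459$.

**Lemma 5.2.** A wedge between two inner lines at distances $a,b$ has score at most
$$\nu\Big(1-\tfrac52\min\big(\zeta(a)+\zeta(b),\,1\big)\Big).\tag{5.4}$$
If it has angle $\theta$ and a heavy corner, its score is also at most $\nu-\frac2{11}(\theta-\theta_0)$.

**Proof:** Fix $a$ and $b$, and let $\theta\ge\arccos(ab)$ vary. Suppose first that the corner is heavy, so that $x=1-q>9/19$. By (5.2), $1/x\ge1/(1-b^2)+1/3$, and therefore
$$q-b^2\ge\frac{x^2}{3-x}\ge\frac{27}{304}.$$
The same holds for $q-a^2$. Differentiating (5.1) gives
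$$\frac{dk}{d\theta}=\frac q2,\qquad k\frac{dq}{d\theta}=q\,\frac{a\sqrt{q-a^2}+b\sqrt{q-b^2}}{a/\sqrt{q-a^2}+b/\sqrt{q-b^2}}\ge\frac{27}{304}\,q.$$
The score is $k\big(\frac5{3q}-\frac{245}{66}\big)$. For $2/5\le q\le10/19$, its derivative in $\theta$ is at most
$$\Big(\frac56-\frac{245}{132}q\Big)-\frac5{3q}\cdot\frac{27}{304}\le\frac1{11}-\frac9{32}<-\frac2{11}.$$
Once there is no heavy corner, the score keeps decreasing, because the area increases. So it is enough to prove (5.4) at $\theta=\arccos(ab)$. The second assertion then follows, because (5.4) is at most $\nu$ and $\arccos(ab)\le\theta_0$.

Let $c=ab=\cos\theta$ and $\zeta=\zeta(a)+\zeta(b)=\log(4c)/\log(2\beta)$. Then
$$k=\frac{c\,(2-a^2-b^2)}{2\sin\theta}=\frac{c\sin\theta}2\,(2-q),\qquad q\ge\frac{2c}{1+c}.$$

*Case 1: the corner is heavy.* Then $c<5/14$. The function $(2-q)\big(\frac5{3q}-\frac{245}{66}\big)$ decreases for $q\le10/19$. So the score is at most its value at $q=2c/(1+c)$, which is
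$$\tan\frac\theta2\,\Big(\frac56-\frac{95}{33}c\Big)=\nu\rho\Big(1-\frac{19}3u\Big),\qquad u=4c-1,\quad\rho=\sqrt{\frac53\cdot\frac{1-c}{1+c}}.$$
Here $0.88<\rho\le1$. If $u\le3/19$, use $\rho\le1$, and otherwise use $\rho>0.88$. In both cases $\rho(1-\frac{19}3u)\le1-5.5u$. Finally, $\frac52\zeta\le\frac52u/\log(2\beta)\le5.5u$.

*Case 2: the corner is not heavy, and $c\le\beta/2$.* Since $a,b\ge1/2$, we have $a^2+b^2\le\frac14+4c^2$. The function $(\frac74-4c^2)/\sqrt{1-c^2}$ is decreasing. Hence
$$k\ge\frac{c\,(\frac74-4c^2)}{2\sqrt{1-c^2}}\ge k_1\frac c{\beta/2}=k_1(2\beta)^{\zeta-1}\ge k_1\Big(1-\frac53(1-\zeta)\Big).$$
So the score $-\frac6{11}k$ is at most $\nu(1-\frac52\zeta)$.

*Case 3: $c\ge\beta/2$.* The corner is not heavy. Since $a,b\le\beta$, we have $c\le5/8$ and $a^2+b^2\le\frac58+\frac85c^2$. The concave function $c(\frac{11}8-\frac85c^2)$ is larger at $5/8$ than at $\beta/2$, and $1/\sin\theta$ increases with $c$. So $k\ge k_1$, and the score is at most $-\frac32\nu$. $\blacksquare$

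**Proof of Proposition 5.1:** Let $m$ be the number of inner lines. The rays through their feet cut $Q$ into *sections*. A section is either a single wedge or contains an outer line. In the second case it has no heavy corner.

**Case A: $m\ge5$.** We first check that (5.4) bounds the score of every section, where $a,b$ are the distances of its two inner lines.

Suppose the section contains an outer line. Its first wedge has angle greater than $\arccos a$ and contains the circular sector of radius $a$. So this wedge has area at least $\frac12a^2\arccos a$. That function is log-concave, so on $[\frac12,\beta]$ it is at least the smaller of its endpoint values, which is $\pi/24$. The same holds for the last wedge. The section therefore has area at least $\pi/12>k_1$, and its score is less than $-\frac32\nu$, as required.

Let $\zeta_1,\dots,\zeta_m$ belong to the inner lines in cyclic order, and put $\eta_i=\min(\zeta_i+\zeta_{i+1},1)$. By (5.4), we must show that $\sum\eta_i\ge2m/5$. The $i$th section has angle at least $g(\zeta_i+\zeta_{i+1})$, where
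$$g(\zeta)=\arccos\big((2\beta)^\zeta/4\big).$$
The function $g$ is concave on $[0,2]$, with $g(0)=\theta_0$, $g(1)=\theta_1$, and $g(2)=\arccos\frac58$.

Let $m=5$. If $\sum\zeta_i<1$, then concavity on $[0,1]$ shows that the angles add up to at least
$$5\theta_0-2(\theta_0-\theta_1)\sum\zeta_i>3\theta_0+2\theta_1=2\pi,$$
which is impossible. So $\sum\zeta_i\ge1$. If every $\eta_i$ equals $\zeta_i+\zeta_{i+1}$, this gives $\sum\eta_i\ge2$. If instead $\zeta_i+\zeta_{i+1}>1$ for some $i$, then $\eta_{i-1}+\eta_i+\eta_{i+1}\ge\zeta_i+1+\zeta_{i+1}>2$.

Let $m\ge6$. Concavity on $[0,2]$ gives $g(\zeta)\ge75^\circ-25^\circ\min(\zeta,1)$. Adding the angles gives $\sum\eta_i\ge3m-14.4\ge2m/5$.

**Case B: $m\le4$.** By (5.1), $k\le q/2$. So a heavy corner satisfies
$$k\,e(q)\le\frac56-\frac{19}{12}q\le\frac15.$$
The region $Q$ contains the disk of radius $1/2$, so $\frac6{11}\operatorname{area}(Q)\ge\frac{3\pi}{22}>\frac25$. We may therefore assume that there are at least three heavy corners.

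By (5.1), $q\ge\frac14\sec^2(\theta/2)$. Thus a wedge with a heavy corner has angle less than $2\pi/3$, and we must have $m=4$. If there are four heavy corners, their angles add up to $2\pi$. Convexity of $\sec^2$ then gives $\sum q\ge2$, so $\sum k\,e(q)\le\frac16$, and we are done.

There remains the case of exactly three heavy corners. Let $\Theta$ be the angle of the fourth section. Let $C(a)$ be the area of the cap that a line at distance $a$ cuts from the disk $|z|^2\le2/3$. The kite of area $k_1$ has its corner on the boundary of this disk, so
$$k_1=\tfrac13\theta_1-\tfrac12C(\tfrac12)-\tfrac12C(\beta).$$
Suppose the fourth section contains $j$ outer lines that cut this disk. Counting only the area inside the disk, we find that the section has area at least
$$\tfrac13\Theta-C(\tfrac12)-jC(\beta)=2k_1+\tfrac13(\Theta-2\theta_1)-(j-1)C(\beta).\tag{5.5}$$

If $j\le1$, the second assertion of Lemma 5.2 and (5.3) bound the total score by
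$$3\nu-\tfrac2{11}(2\pi-\Theta-3\theta_0)-\tfrac6{11}\Big(2k_1+\tfrac13(\Theta-2\theta_1)\Big)=0.$$

If $j\ge2$, then $\Theta>(j+1)\arccos\frac23>0.84(j+1)$. Since $2\theta_1<2.34$ and $C(\beta)<0.02$, the quantity (5.5) exceeds $2k_1$. The total score is then at most $3\nu-\frac{12}{11}k_1=0$. $\blacksquare$

## Section 6. Four dimensions

**Theorem 6.1.** Every packing of $\mathbb R^4$ has density at most
$$\frac{5\delta_4+6\sigma_4}{11}=\frac{5\pi^2}{176}+\frac{9\pi}{11\sqrt5}\Big(5\arccos\frac14-2\pi\Big)<0.63375.$$

For a tight $4$-simplex $S$ we have $N(S)\ge5$. Put
$$\epsilon(S)=\max\Big(0,\ \frac5{N(S)-3}-\frac32\Big).$$

**Lemma 6.2.** A tight $4$-simplex $S$ has density at most $\delta_4+(\sigma_4-\delta_4)\,\epsilon(S)$.

**Proof:** The Appendix shows that $\varphi_4(2/5)<\delta_4$. So if the excess $s$ is at least $2/5$, the density is at most $\delta_4$.

Let $s<2/5$. By Proposition 3.4 and the convexity of $\varphi_4$, the density is at most $\delta_4+(\sigma_4-\delta_4)(1-\frac52s)$. The function $N=\max_t\,(2\cdot\mathbf 1^Tt-t^TAt)$ is a maximum of affine functions of $Y$, so it is convex. As in Proposition 3.4, it follows that
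$$N(S)\le N(S(s))=3+\frac2{1-s}.$$
This says that $1-\frac52s\le\frac5{N(S)-3}-\frac32$. $\blacksquare$

Let $T$ be a tight triangle of centers. By Lemma 2.1(c), it is dual to a two-dimensional Voronoi face $P_T$, which contains the circumcenter of $T$ in its relative interior. Let $K_T$ be the union of the Rogers simplices, at the three vertices of $T$, for which $F_2=P_T$. The sets $K_T$ have disjoint interiors and bounded diameters. By the proof of Lemma 2.3, a tight $4$-simplex $S$ is tiled by the ten sets $S\cap K_T$, where $T$ runs over its triangles.

**Lemma 6.3.** For every tight triangle $T$,
$$\sum_S\epsilon(S)\operatorname{vol}(S\cap K_T)\le\frac6{11}\operatorname{vol}(K_T),$$
where the sum runs over the tight $4$-simplices that have $T$ as a face.

**Proof:** Put $N=N(T)\ge3$. In the plane of $P_T$, place the origin at the circumcenter of $T$ and take $\sqrt{2/N}$ as the unit of length. The squared distance in $\mathbb R^4$ from a point $z$ of this plane to the vertices of $T$ is then
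$$2-\frac2N\big(1-|z|^2\big).\tag{6.1}$$

We first show that the sides of $P_T$ give a fan. Consider a center $p\notin T$ for which the line of points equidistant from $T\cup p$ meets the open unit disk. Let $a$ be the distance of this line from $0$. By (6.1), $T\cup p$ is tight. Its circumcenter is the foot of the line, and $N(T\cup p)=N/(1-a^2)$. Lemma 2.1(b) gives $a^2\ge1/(N+1)$. By Lemma 2.1(c), the foot is strictly closer to $T$ than to any center outside $T\cup p$.

Take two such centers $p,p'$, with lines at distances $a,b$. If the lines do not meet in the open disk, they cut off disjoint caps. The angle between their normals is then at least $\arccos a+\arccos b\ge\arccos(ab)$.

Suppose instead that they meet at a point $z$ with $q=|z|^2<1$. Then $S=T\cup p\cup p'$ is tight, with circumcenter $z$ and $N(S)=N/(1-q)$. The second inequality of Lemma 2.1(b) is exactly (5.2), so the angle is again at least $\arccos(ab)$.

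The lines therefore form a fan, whose region $Q$ is the part of $P_T$ in the unit disk. Its corners are the circumcenters of the simplices $S$ in the sum.

The set $K_T$ is the union of the six convex hulls of $P_T$ with a vertex of $T$ and the midpoint of an edge of $T$ at that vertex. The part of $K_T$ obtained in this way from a polygon inside $P_T$ has volume proportional to the area of that polygon. The part obtained from the kite of $S$ is $S\cap K_T$. If $k_S$ is the area of that kite, we must show that
$$\sum_S\epsilon(S)\,k_S\le\tfrac6{11}\operatorname{area}(P_T).\tag{6.2}$$

Dilate the lines by $\kappa=\frac12\sqrt{N+1}\ge1$, and discard those that no longer meet the open unit disk. The result is a fan in which all distances are at least $1/2$. Its region $Q'$ lies in $\kappa P_T$.

Suppose $\epsilon(S)>0$. Then $N/(1-q)<19/3<N+4$, so $q<4/(N+4)$ and $q'=\kappa^2q<1$. Thus $\kappa z$ is a corner of $Q'$, and its kite has area $\kappa^2k_S$. Moreover,
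$$N(1-q')-3(1-q)=(N-3)\Big(1-\frac{N+4}4\,q\Big)\ge0.$$
Hence $N(S)\ge3/(1-q')$, which gives $\epsilon(S)\le e(q')$. Proposition 5.1, applied to $Q'$, now yields (6.2). $\blacksquare$

**Proof of Theorem 6.1:** Let $B$ be a ball of radius $L$. By Lemmas 2.3 and 6.2, the covered volume in $B$ is at most
$$\delta_4\operatorname{vol}(B)+(\sigma_4-\delta_4)\sum_{S\subset B}\epsilon(S)\operatorname{vol}(S)+O(L^3),$$
where the sum runs over tight $4$-simplices. Split each $S$ into its ten pieces $S\cap K_T$ and apply Lemma 6.3. The sum is then at most $\frac6{11}\operatorname{vol}(B)+O(L^3)$. Divide by $\operatorname{vol}(B)$ and let $L\to\infty$. The value of $\sigma_4$ is given in the Appendix. $\blacksquare$

**Remark 6.4.** The constant $6/11$ in Lemma 6.3 cannot be improved. By (5.3), three regular simplices and two copies of $S(2/3)$ close up around an equilateral triangle of side $2$. The resulting polygon consists of three kites of area $\sqrt{15}/20$ with $\epsilon=1$ and two kites of area $\sqrt{15}/16$ with $\epsilon=0$, which gives equality. To go further by this method, one must use the amount by which other tiles fall below $\delta_4$, or consider several triangles at once.

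## References

1. K. Bezdek, Improving Rogers' upper bound for the density of unit ball packings via estimating the surface area of Voronoi cells from below in Euclidean $d$-space for all $d\ge8$, Discrete Comput. Geom. 28 (2002), 75–106.
2. D. Bhattacharjee, U. Bhattacharya, P. Mandal, and S. Bhattacharya, The sphere packing problem in dimension 4 and the twenty-four-cell conjecture, arXiv:2609.25120.
3. H. Cohn and N. Elkies, New upper bounds on sphere packings I, Ann. of Math. 157 (2003), 689–714.
4. H. Cohn, D. de Laat, and A. Salmon, Three-point bounds for sphere packing, arXiv:2206.15373.
5. T. C. Hales, Sphere packings II, Discrete Comput. Geom. 18 (1997), 135–149.
6. T. C. Hales, A proof of the Kepler conjecture, Ann. of Math. 162 (2005), 1065–1185.
7. T. C. Hales, Dense Sphere Packings: A Blueprint for Formal Proofs, Cambridge University Press, 2012.
8. D. de Laat, F. M. de Oliveira Filho, and F. Vallentin, Upper bounds for packings of spheres of several radii, Forum Math. Sigma 2 (2014), e23.
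9. C. Marchal, Study of the Kepler's conjecture: the problem of the closest packing, Math. Z. 267 (2011), 737–765.
10. D. J. Muder, Putting the best face on a Voronoi polyhedron, Proc. London Math. Soc. (3) 56 (1988), 329–348.
11. R. A. Rankin, The closest packing of spherical caps in $n$ dimensions, Proc. Glasgow Math. Assoc. 2 (1955), 139–144.
12. I. Rivin, Some observations on the simplex, arXiv:math/0308239.
13. C. A. Rogers, The packing of equal spheres, Proc. London Math. Soc. (3) 8 (1958), 609–620.
14. R. Tutunov, A. Maraval, A. Grosnit, X. Li, J. Wang, and H. Bou-Ammar, Model-based and sample-efficient AI-assisted math discovery in sphere packing, arXiv:2512.04829.

## Appendix

We evaluate $\varphi_4$ and $\varphi_3$. The volumes and dihedral angles below are read off from the Gram matrix of $S(s)$ and its inverse.

**Dimension four.** Let $\Sigma$ be the sum of the ten dihedral angles of a $4$-simplex. Measure its angle at each face as a fraction of the full angle. The Gram–Euler relation says that the alternating sum of these fractions over all nonempty faces is zero.

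The triangles contribute $\Sigma/2\pi$, the facets $5/2$, and the simplex itself $1$. The edges contribute $(3\Sigma-10\pi)/4\pi$, by the area formula for spherical triangles. So the vertices contribute $\Sigma/4\pi-1$, and the sectors have total volume $\frac\pi8(\Sigma-4\pi)$.

For $S(s)$,
$$\Sigma=\arccos\frac{1-3s}4+6\arccos\sqrt{\frac{1+s}{8(2-s)}}+3\arccos\frac{1-s}{4-2s},\qquad\operatorname{vol}=\frac{\sqrt{(1+s)(5-3s)}}6.$$
At $s=0$ this gives
$$\sigma_4=\frac{3\pi}{2\sqrt5}\Big(5\arccos\frac14-2\pi\Big)\approx0.647818.$$
At $s=2/5$ the three angles satisfy
$$\arccos\big(-\tfrac1{20}\big)<1.62082,\qquad\arccos\tfrac{\sqrt7}8<1.23374,\qquad\arccos\tfrac3{16}<1.38219.$$
Thus $\Sigma-4\pi<0.60346$, while the volume is $\sqrt{133}/30>0.38441$. Hence
$$\varphi_4(2/5)<0.6165<\pi^2/16,$$
as used in Lemma 6.2. Since $\varphi_4(1/3)\approx0.6193>\pi^2/16$, we also get $2.309<\lambda_4<2.367$.

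**Dimension three.** Here $\varphi_3(s)=(2\Sigma-4\pi)/(3\operatorname{vol})$, where
$$\Sigma=\arccos\frac{1-2s}3+4\arccos\sqrt{\frac{1+s}{3(3-s)}}+\arccos\frac{1-s}{3-s},\qquad\operatorname{vol}=\frac23\sqrt{(1+s)(2-s)}.$$
This gives $\varphi_3(9/16)\approx0.72108$ and $\varphi_3(0.57)\approx0.72081$. These values lie on either side of $\delta_3\approx0.72090$, so $2.5<\lambda_3<2.506$.
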